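\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}

\title{\textbf{On the error term in the mean square of the $\zeta$ function}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cE(T)$ be the error term in the mean square formula for $\zeta$ on the critical line. We prove that $\cE(T)=O_\eps(T^{97/312+\eps})$, where $\frac{97}{312}=0.31089\ldots$, improving on the exponent $\frac{1515}{4816}=0.31457\ldots$ of Bourgain and Watt (2018). We extend the estimate uniformly to $\Re(s)\in[\frac14,\frac34]$. We also show that $|\cE(T)|\le 20\,T^{1/3}\log T$ for $T\ge100$, improving on the explicit bounds of Dona and Zuniga Alterman (2021) and of Simoni\v{c} and Starichkova (2021). The main tool is decoupling, iterated on a space of lattices.
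\end{abstract}

\section{Introduction}

The mean square of $\zeta$ on vertical lines has been studied for over a hundred years. On the critical line one writes
\begin{equation}\label{eq:E}
\int_0^T\left|\zeta\left(\tfrac12+it\right)\right|^2dt=T\log T+(2\gamma-1-\log 2\pi)T+\cE(T).
\end{equation}
Ingham \cite{Ing28} proved that $\cE(T)\ll T^{1/2}\log T$, and Balasubramanian \cite{Bal78} brought the exponent below $\frac13$. The method of Bombieri and Iwaniec \cite{BI86}, in the form given to it by Iwaniec and Mozzochi \cite{IM88}, led to the exponents $\frac7{22}$ \cite{HH90}, $\frac{131}{416}$ \cite{Wat10} and finally $\frac{1515}{4816}$, due to Bourgain and Watt \cite{BW18}. The conjectured exponent is $\frac14$, which would be optimal by Good \cite{Goo77}. For the related Gauss circle problem, Cen, Gao, Zhang and Zhang \cite{CGZZ26} recently reached $\frac{209}{670}=0.31194\ldots$, passing the value $\frac5{16}$ once suggested as a limit of the method.

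For $\tau\neq\frac12$ the corresponding formula is
\begin{equation}\label{eq:Etau}
\int_0^T|\zeta(\tau+it)|^2dt=\zeta(2\tau)T+\frac{\zeta(2-2\tau)}{(2-2\tau)(2\pi)^{1-2\tau}}T^{2-2\tau}+\cE_\tau(T).
\end{equation}
It tends to \eqref{eq:E} as $\tau\to\frac12$, so we set $\cE_{1/2}=\cE$. For $\frac12<\tau<\frac34$, Matsumoto \cite{Mat89} obtained the exponent $\frac1{1+4\tau}$, and Ivi\'c and Matsumoto \cite{IM96} obtained smaller ones, such as $\frac23(1-\tau)$ and $\frac{51-56\tau}{65}$.

Bounds with numerical constants are weaker. Following Atkinson \cite{Atk39}, Dona and Zuniga Alterman \cite{DZ21} showed that $|\cE(T)|\le18.169\sqrt T\log^2T$ for $T\ge100$. For $\frac14\le\tau\le\frac34$ they bounded $\cE_\tau(T)$ by an explicit multiple of $(\tau-\frac12)^{-2}T^{1/2+\max\{0,1-2\tau\}}\log^2T$. Simoni\v{c} and Starichkova \cite{SS21} then proved that $|\cE(T)|\le J(T_0)T^{1/3}\log^{5/3}T$ for $T\ge1.1T_0$, with $J(T_0)$ tabulated for $T_0\ge10^{30}$. Their method allows any power of the logarithm above $\frac32$.

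We improve on both kinds of estimate. Throughout, $e(x)=e^{2\pi ix}$, and $\eps>0$ is arbitrary and may change from line to line. The symbols $O$, $\ll$, $\asymp$ have their usual meaning, with constants that may depend on $\eps$ but never on $\tau$, while $O^*(h)$ denotes a quantity of modulus at most $h$.

\begin{theorem}\label{th:main}
Let $T\ge2$. Then
\[
\cE(T)\ll T^{\frac{97}{312}+\eps}.
\]
More generally, uniformly for $\frac14\le\tau\le\frac34$, and with $\delta=|4\tau-2|$,
\[
\cE_\tau(T)\ll T^{\vartheta(\tau)+\max\{0,1-2\tau\}+\eps},\qquad \vartheta(\tau)=\frac{97}{312}(1-\delta)+\frac2{17}\,\delta .
\]
\end{theorem}

\begin{theorem}\label{th:explicit}
Let $T\ge100$. Then $|\cE(T)|\le20\,T^{1/3}\log T$.
\end{theorem}

Both results are unconditional. We do not compute the constant in Theorem~\ref{th:main}, and we do not reach the conjectured exponent $\frac14$. The endpoint value $\frac2{17}$ needs only classical exponent pairs; the new input is the number $\frac{97}{312}$. Theorem~\ref{th:explicit} is sharper than the bound of \cite{DZ21} for all $T\ge100$. It is also sharper than every tabulated bound of \cite{SS21}, since there $J(T_0)\log^{2/3}T_0>70$.

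\subsection{Strategy and layout}

Poisson summation reduces Theorem~\ref{th:main} to double exponential sums with the phase of Atkinson's formula \cite{Atk49}. We cut such a sum into narrow sectors. Each piece is essentially the value of one function at a point of a space $\cX$ of lattices, so we need a high moment of that function on $\cX$. This takes the place of the first spacing problem of \cite{BI86,IM88}.

A small motion in $\cX$ multiplies each term by a character whose frequency lies on the cone over the twisted cubic. Hence we can decouple in $L^{12}$ into narrower sectors. An element of $\mathrm{SL}_2(\R)$ widens these again and preserves the measure on $\cX$, so the step can be repeated. When it stops, the function is a superposition of products of two theta functions. For these we run the same argument in $L^{20}$, with the moment curve in $\R^4$. With a twelfth moment, the second spacing problem is needed only at a scale where it is elementary.

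Several ingredients come from earlier work. Decoupling was brought to the first spacing problem in \cite{Bou17,BW18}; the cone estimates of \cite{BW18,CGZZ26} use exponents between $4$ and $6$. Alternating linearization and rescaling is familiar from variable coefficient decoupling \cite{BHS20}. Spaces of affine lattices were used for theta sums by Marklof \cite{Mar03} and for $\sqrt n$ modulo $1$ by Elkies and McMullen \cite{EM04}. We control the cusp by a height function, as in \cite{EMM98}. For short sums we follow Heath-Brown \cite{HB17}; a two-variable version of degree five, containing a divisor count like ours, appears in \cite{CGZZ26}.

In \S\ref{sec:tools} we introduce $\cX$ and prove the iterative step. In \S\ref{sec:mean} we state three bounds for exponential sums, deduce Theorem~\ref{th:main}, and then prove the bounds. In \S\ref{sec:num}, whose argument is independent of the rest, we prove Theorem~\ref{th:explicit}.

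\section{Bounds on functions on a space of lattices}\label{sec:tools}

We call a smooth function \emph{tame} on an open set if it varies in a family whose members are supported in one compact subset of that set and have uniformly bounded derivatives of each order. Implied constants may depend on the family. We fix a smooth $\beta$ supported in $[-1,1]$ with $\sum_{j\in\Z}\beta(r-j)=1$.

\begin{remark}\label{re:Ck}
Suppose that a collection of seminorms is uniformly bounded on every tame family supported in a given compact set. Then these seminorms are $O(\|w\|_{C^k})$ for some $k$. Otherwise there would be $w_k$ with $\|w_k\|_{C^k}\le1$ on which one of them exceeds $k$, and $\{w_k\}$ is tame.
\end{remark}

In this section $A\ge2$, and $j$ runs over the integers with $|j|\le CA$, for a fixed $C\ge1$.

\begin{theorem}[\textbf{Decoupling}]\label{th:dec}
Consider either of the cases
\begin{align*}
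\mathrm{(a)}\quad &p=20, & \mathcal C_j&=\{(r,r^2,r^3,r^4):|Ar-j|\le1\},\\
\mathrm{(b)}\quad &p=12, & \mathcal C_j&=\{\varrho\,(1,r,r^2,r^3):|Ar-j|\le1,\ C^{-1}\le\varrho\le C\}.
\end{align*}
If $F_j$ are Schwartz functions on $\R^4$ with Fourier support within distance $A^{-4}$ of $\mathcal C_j$, then $\|\sum_jF_j\|_{L^p}\ll A^\eps(\sum_j\|F_j\|_{L^p}^2)^{1/2}$.
\end{theorem}

\begin{proof}
Bourgain, Demeter and Guth \cite[Thm.~1.2]{BDG16} proved this inequality for the $O(A^{-n})$-neighbourhood of the curve $(r,\dots,r^n)$, with $p=n(n+1)$; see also \cite{GLYZ21}. Case (a) is $n=4$.

Case (b) follows from $n=3$ by the iteration of Pramanik and Seeger \cite{PS07}. Let $B=A^{1/m}$ with $m$ large. At a cost $O(B^3)$, a smooth Fourier cutoff confines the first coordinate to $\varrho_0(1+O(B^{-3}))$. Consider the $j$ with $j/A\in[r_0,r_0+\lambda]$, where $B/A\le\lambda\le1$, and put $r'=(r-r_0)/\lambda$. The linear map $\varrho_0(1,r,r^2,r^3)\mapsto(1,r',r'^2,r'^3)$ has norm $O(\lambda^{-3})$. It brings the last three coordinates of the supports within $O(B^{-3})$ of $(r',r'^2,r'^3)$. The case $n=3$ and Fubini's theorem then decouple into intervals of length $\lambda/B$ at a cost $O(B^\eps)$. We do this $m$ times.
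\end{proof}

Let $\cX$ be the set of pairs $x=(\Lambda,\chi)$, where $\Lambda\subset\R^2$ is a lattice of covolume $1$ and $\chi:\Lambda\to\mathbb C$ satisfies $|\chi|=1$ and $\chi(\xi+\xi')=(-1)^{\det(\xi,\xi')}\chi(\xi)\chi(\xi')$. An example is $x_0=(\Z^2,(-1)^{\xi_1\xi_2})$. For a Schwartz function $f$ on $\R^2$ we write
\[
x(f)=\sum_{\xi\in\Lambda}\chi(\xi)f(\xi).
\]
Let $\mathcal G$ be the group of operators $(hf)(\xi)=e(z\cdot\xi)f(g\xi)$ with $z\in\R^2$ and $g\in\mathrm{SL}_2(\R)$. We call $g$ the \emph{matrix} of $h$. The rule $(xh)(f)=x(hf)$ defines a transitive action on $\cX$, and $xh$ has lattice $g\Lambda$. For given $\Lambda$ the possible $\chi$ form a torus. Haar measure on lattices and on these tori gives a $\mathcal G$-invariant probability measure $dx=d\chi\,d\Lambda$.

Define the height $y=y(\Lambda)=\max\{1,\max_{0\ne v\in\Lambda}|v|^{-2}\}$, and put
\[
g_j=\begin{pmatrix}A^{-1/2}&0\\0&A^{1/2}\end{pmatrix}\begin{pmatrix}1&0\\-2j/A&1\end{pmatrix}.
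\]
We use three standard facts. A disc of radius $R\ge1$ contains $O(R^2y^{1/2})$ points of $\Lambda$. The set $\{y>Y\}$ has measure $O(1/Y)$. Finally, $\|g\|^{-2}\le y(g\Lambda)/y(\Lambda)\le\|g\|^2$.

If $|f(\xi)|\le(1+|\xi|)^{-3}$, then $x(f)\ll y^{1/2}$, and $\int|x(f)|^2d\chi\ll y^{1/2}$ by Parseval's identity. As $y^{1/2}$ is integrable, we get for every $f$ and $k\in\{10,12\}$
\begin{equation}\label{eq:crude}
\Big(\int_\cX|x(f)|^ky^{1-k/2}dx\Big)^{1/k}\ll\sup_\xi(1+|\xi|)^3|f(\xi)|.
\end{equation}

\begin{lemma}\label{le:height}
We have $\sum_jy(g_j\Lambda)\ll y(\Lambda)A\log A$.
\end{lemma}

\begin{proof}
Since $\|g_j^{-1}\|\ll\sqrt A$, only primitive $v\in\Lambda$ with $|v|\ll\sqrt A$ matter. We have $|g_jv|^2=(v_1^2+(Av_2-2jv_1)^2)/A$. Treating $|v_2|\le4C|v_1|$ and $|v_2|>4C|v_1|$ separately, we find $\sum_j|g_jv|^{-2}\ll A|v|^{-2}$. Non-parallel lattice vectors of length at most $R$ make an angle of at least $R^{-2}$, so there are $O(1+R^2)$ primitive ones. Thus $\sum_v|v|^{-2}\ll y+\log A$.
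\end{proof}

For Schwartz functions $\psi_1,\psi_2$ on $\R$, let
\[
\cA(\psi_1,\psi_2)(\xi)=\int_\R\psi_1\left(s+\tfrac{\xi_1}2\right)\overline{\psi_2\left(s-\tfrac{\xi_1}2\right)}e(-s\xi_2)\,ds.
\]
Applying one of the following operators to both $\psi_i$ changes $\cA$ as shown.
\begin{center}
\begin{tabular}{|l|l|l|}\hline
modulation & $\psi(s)\mapsto e(bs)\psi(s)$ & $e(b\xi_1)\cA(\xi)$\\
translation & $\psi(s)\mapsto\psi(s+b)$ & $e(b\xi_2)\cA(\xi)$\\
chirp & $\psi(s)\mapsto e(bs^2)\psi(s)$ & $\cA(\xi_1,\xi_2-2b\xi_1)$\\
dilation & $\psi(s)\mapsto\lambda^{1/2}\psi(\lambda s)$ & $\cA(\lambda\xi_1,\xi_2/\lambda)$\\
free evolution & $\hat\psi(\omega)\mapsto e(b\omega^2)\hat\psi(\omega)$ & $\cA(\xi_1+2b\xi_2,\xi_2)$\\ \hline
\end{tabular}
\end{center}
Let $\mathcal G'$ be the group generated by these operators and the scalars of modulus $1$. Each $U\in\mathcal G'$ satisfies $\cA(U\psi_1,U\psi_2)=h\cA(\psi_1,\psi_2)$ for some $h\in\mathcal G$, and every $h$ arises in this way. The matrix of $U$ is by definition that of $h$.

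Poisson summation in $\xi_2$ gives $x_0(\cA(\psi_1,\psi_2))=\sum_m\psi_1(m)\overline{\sum_n\psi_2(n)}$. For each $x=x_0h$ choose a corresponding $U$, and define the tempered distribution $\Theta_x(\psi)=\sum_n(U\psi)(n)$. Then
\begin{equation}\label{eq:factor}
x(\cA(\psi_1,\psi_2))=\Theta_x(\psi_1)\overline{\Theta_x(\psi_2)}\qquad(x\in\cX).
\end{equation}
In particular $|\Theta_x(\psi)|$ is continuous in $x$, and $|\Theta_x(U\psi)|=|\Theta_{xh}(\psi)|$ whenever $U$ corresponds to $h$.

We work in two settings, matching the cases of Theorem~\ref{th:dec}:
\begin{itemize}
\item[(a)] functions $\phi$ on $\R$, operators in $\mathcal G'$, $\ell_x(\phi)=\Theta_x(\phi)$, $(p,q)=(20,4)$;
\item[(b)] functions $\phi$ on $\R^2$, operators in $\mathcal G$, $\ell_x(\phi)=x(\phi)$, $(p,q)=(12,5)$.
\end{itemize}
In both we use the seminorm
\[
\|\phi\|_*=\Big(\int_\cX|\ell_x(\phi)|^py^{-q}dx\Big)^{1/p}.
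\]
By invariance of $dx$, an operator with matrix $g$ changes $\|\phi\|_*$ by a factor between $\|g\|^{-1}$ and $\|g\|$.

\begin{lemma}[\textbf{Iterative step}]\label{le:step}
Let $\phi=\sum_j\phi_j$ and $\phi_j=A^{-1/2}V_j\phi_j'$, where the operator $V_j$ has matrix $g_j$. For $u\in\R^4$ with $|u|\le A^5$, let $U_u$ be an operator with matrix $I+O(1/A)$. Suppose that there are Schwartz functions $P_j(u)$, depending continuously on $u\in\R^4$, such that
\begin{itemize}
\item[(i)] $\|U_u\phi_j-P_j(u)\|_*\ll1/A$ for $|u|\le A^5$;
\item[(ii)] $\|P_j(u)\|_*\ll(A+|u|)^{O(1)}$ for all $u$;
\item[(iii)] for every $x$, the function $u\mapsto\ell_x(P_j(u))$ has Fourier support in $\mathcal C_j$.
\end{itemize}
Then $\|\phi\|_*\ll A^\eps(1+\max_j\|\phi_j'\|_*)$.
\end{lemma}

\begin{proof}
Put $y_j=y(g_j\Lambda)$, and define $\|\cdot\|_j$ like $\|\cdot\|_*$ with $y_j$ in place of $y$. Take a Schwartz function $\omega$ with $|\omega|\ge1$ on the unit ball and Fourier support in that ball. For fixed $x$, apply Theorem~\ref{th:dec} to $F_j(u)=\omega(u/A^4)\ell_x(P_j(u))$. By H\"older's inequality,
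\[
\Big\|\sum_jF_j\Big\|_{L^p}^p\ll A^\eps\Big(\sum_jy_j^{\frac{2q}{p-2}}\Big)^{\frac p2-1}\sum_jy_j^{-q}\|F_j\|_{L^p}^p\ll A^{\frac p2-1+\eps}y^q\sum_jy_j^{-q}\|F_j\|_{L^p}^p,
\]
where we used Lemma~\ref{le:height} and $\frac{2q}{p-2}\le1$. Dividing by $y^q$ and integrating over $\cX$, we obtain
\begin{equation}\label{eq:step}
\int_{|u|\le A^4}\Big\|\sum_jP_j(u)\Big\|_*^pdu\ll A^{\frac p2-1+\eps}\sum_j\int_{\R^4}|\omega(u/A^4)|^p\,\|P_j(u)\|_j^p\,du.
\end{equation}
On the left, $\|\phi\|_*\ll\|U_u\phi\|_*\ll\|\sum_jP_j(u)\|_*+1$ by (i).

On the right, $y\ll Ay_j$ gives $\|\cdot\|_j\ll A^{1/2}\|\cdot\|_*$, so by (ii) the region $|u|>A^5$ contributes $O(1)$. If $|u|\le A^5$ and $g$ is the matrix of $U_u$, then $g_jgg_j^{-1}$ is bounded. By invariance of $dx$,
\[
\|U_u\phi_j\|_j\ll\|\phi_j\|_j=A^{-1/2}\|\phi_j'\|_*.
\]
Hence $\|P_j(u)\|_j\ll A^{-1/2}(1+\|\phi_j'\|_*)$ by (i). We insert this in \eqref{eq:step}, noting that there are $O(A)$ values of $j$.
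\end{proof}

\section{The mean square of $\zeta$ in $\left[\frac14,\frac34\right]+i\R$}\label{sec:mean}

Let $X$ be large; it will be about $\frac T{2\pi}$. The phase of Atkinson's formula is
\[
\varphi(n)=\sqrt{Xn+\tfrac{n^2}4}+2X\operatorname{arsinh}\sqrt{\tfrac n{4X}}=2\sqrt{Xn}\left(1+\frac n{24X}+\cdots\right),
\]
where the bracket is a power series in $n/X$. For $H_1,H_2\gg1$ and $w$ tame on $(0,\infty)^2$, put
\begin{gather*}
S=\sum_{a,b}(-1)^{ab}\,w\Big(\frac a{H_1},\frac b{H_2}\Big)e(\varphi(ab)),\\
N=H_1H_2,\qquad H=\max\{H_1,H_2\},\qquad V=H^2/N,\qquad F=\sqrt{XN}.
\end{gather*}
We have three estimates for $S$.

\begin{proposition}\label{pr:pairs}
If $N\le X^{4/5}$, then $S\ll N\min\{F^{1/14}H^{-2/7},F^{1/5}H^{-17/30}\}$.
\end{proposition}

\begin{proposition}\label{pr:short}
If $X^{1/5}\le N\le X^{3/11}$, then $S\ll X^\eps N^{41/42}(1+FN^{-5/2})^{1/42}$.
\end{proposition}

\begin{proposition}\label{pr:long}
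If $X^{1/5}\le N\le X^{2/5}$ and $V\le F^{1/3}$, then
\[
S\ll X^\eps N^{7/12}F^{1/6}(1+N^2/F)^{1/12}.
\]
\end{proposition}

The first is classical. Split the longer variable by parity and apply an exponent pair $(k,l)$ to it \cite[Ch.~3]{GK91}. Since $F\gg H$, this gives $S\ll NF^kH^{l-k-1}$. We take the pairs $(\frac1{14},\frac{11}{14})$ and $(\frac15,\frac{19}{30})=\frac25(\frac16,\frac23)+\frac35(\frac29,\frac{11}{18})$. Proposition~\ref{pr:short} is proved in \S\ref{sec:short}, and Proposition~\ref{pr:long} in \S\S\ref{sec:theta}--\ref{sec:long}.

\begin{corollary}\label{co:S}
If $N\le X^{5/13}$, then $D:=F^{1/2}|S|/N\ll X^{97/312+\eps}$.
\end{corollary}

\begin{proof}
For $N\le X^{1/5}$ we have trivially $D\ll F^{1/2}\le X^{3/10}$. For $X^{1/5}\le N\le X^{7/26}$, Proposition~\ref{pr:short} gives
\[
D\ll X^{1/4+\eps}N^{19/84}(1+X^{1/2}N^{-2})^{1/42}\ll X^{1/4+19/312+\eps},
\]
because the middle expression increases with $N$. Now let $N\ge X^{7/26}$. If $V\le F^{1/3}$, Proposition~\ref{pr:long} gives
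\[
D\ll X^\eps(X^{1/3}N^{-1/12}+X^{7/24}N^{1/24})\ll X^\eps(X^{97/312}+X^{4/13}).
\]
Otherwise $H^2\ge NF^{1/3}$, and Proposition~\ref{pr:pairs} gives $D\ll X^{11/42}N^{5/42}\le X^{4/13}$. Note that $\frac4{13}=\frac{96}{312}$.
\end{proof}

We now pass to $\zeta$. Let $\frac14\le\tau\le\frac34$ and $\kappa=\tau-\frac12$. Put
\[
m_\tau(t)=\zeta(1+2\kappa)+\zeta(1-2\kappa)(t/2\pi)^{-2\kappa},
\]
understood as a limit when $\kappa=0$. Then $\cE_\tau(T)=\int_0^T(|\zeta(\tau+it)|^2-m_\tau(t))dt$.

\begin{lemma}\label{le:smooth}
Let $U$ be large, and let $\upsilon$ be supported in $[U,4U]$ with $\upsilon^{(k)}\ll_kU^{-2k/3}$ for all $k\ge0$. Then $\int\upsilon(t)(|\zeta(\tau+it)|^2-m_\tau(t))dt\ll1+U^{-2\kappa}$.
\end{lemma}

\begin{proof}
Let $\mathfrak g_t(z)=\pi^{-z}\prod_\pm\Gamma(\frac14+\frac{z\pm it}2)$. By the functional equation, $\mathfrak g_t(z)\prod_\pm\zeta(\frac12+z\pm it)$ is even in $z$, and its poles have $|\Im z|=t$. Moving the line of integration to $\Re z=-2$ shows that
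\[
|\zeta(\tau+it)|^2=\frac1{2\pi i}\int_{(2)}\frac{\mathfrak g_t(z)}{\mathfrak g_t(\kappa)}\sum_{m,n}\frac{(n/m)^{it}}{(mn)^{1/2+z}}\,\frac{2ze^{z^2-\kappa^2}}{z^2-\kappa^2}\,dz+O(e^{-t}).
\]
On a fixed line $\Re z=c$ with $c\ge2$ or $c=-2$, Stirling's formula bounds the $k$-th derivative in $t$ of $\mathfrak g_t(z)/\mathfrak g_t(\kappa)$ by $t^{c-\kappa-k}e^{O(|z|)}$.

The terms with $mn>U^{11/10}$ are negligible, as we see by taking $c$ large. The other terms with $m\ne n$ have $|\log(n/m)|\gg U^{-11/20}$, so they are negligible after repeated integration by parts against $\upsilon$. The diagonal sums to $\zeta(1+2z)$, whose pole is cancelled by $2z$. Moving to $\Re z=-2$, we find that it contributes
\[
\zeta(1+2\kappa)+\zeta(1-2\kappa)\frac{\mathfrak g_t(-\kappa)}{\mathfrak g_t(\kappa)}+O(1/t).
\]
The last quotient is $(t/2\pi)^{-2\kappa}(1+O(|\kappa|/t))$, and the lemma follows.
\end{proof}

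Let $T$ be large, and let $M,M'\ge1$ run over powers of $2$. Fix a smooth $\phi$ supported in $[\frac12,2]$ with $\sum_M\phi(m/M)=1$ for $m\ge1$, and put $P_M(t)=M^\kappa\sum_m\phi(m/M)m^{-\tau-it}$. Then
\begin{equation}\label{eq:blocks}
\zeta(\tau+it)=\sum_{M\le T}M^{-\kappa}P_M(t)+O(T^{-10})\qquad(|t-T|\le T/2).
\end{equation}
Indeed, Mellin inversion gives this with $M\le T^2$, and the blocks with $M>T$ are negligible by Poisson summation. For $M\le T$ we set
\[
M_*=\min\{M,T/M\},\qquad G_M=\min\{T^{97/312},T^{2/17}M_*^{1/2}\}.
\]
Write $\tilde k(\omega)=\int k(v)e^{i\omega v}dv$. We call $k$ \emph{annular} if $\tilde k$ is tame and supported in $\frac12\le|\omega|\le2$. We also fix a Schwartz function $K$ with $\tilde K=1$ on $[-1,1]$ and $\tilde K=0$ outside $[-2,2]$.

\begin{lemma}\label{le:blocks}
Let $|T'-T|\le T/2$. If $k$ is annular, $M'\asymp M$ and $G_M\ll G\ll T$, then
\begin{equation}\label{eq:annular}
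\int_\R k\Big(\frac{t-T'}G\Big)P_M(t)\overline{P_{M'}(t)}\,dt\ll T^\eps G_M+G^3T^{-2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:local}
\int_{|t-T'|\le G_M}|P_M(t)|^2dt\ll T^\eps G_M.
\end{equation}
\end{lemma}

\begin{proof}
Put $X=\frac{T'}{2\pi}$, $H_1=\frac MG$ and $H_2=\frac X{MG}$, so that $N=X/G^2$ and $F=X/G\gg1$. With $\phi_\tau(v)=v^{-\tau}\phi(v)$, the integral in \eqref{eq:annular} is
\[
\frac G{\sqrt{MM'}}\sum_{m,n}\phi_\tau\Big(\frac mM\Big)\phi_\tau\Big(\frac n{M'}\Big)\tilde k\Big(G\log\frac nm\Big)e\Big(X\log\frac nm\Big).
\]
There is no diagonal. By symmetry it suffices to treat $n=m+a$ with $a\ge1$, and then $a\asymp H_1$. Poisson summation in $m$ produces integrals with phase $X\log(1+a/m)+bm$, $b\in\Z$, and with amplitude tame in $(m/M,a/H_1)$.

Unless $b$ is positive and $b\asymp H_2$, the integral is $O(M(F+|b|M)^{-4})$. Such terms contribute $O(MF^{-3})=O(G^3T^{-2})$ in all. For the other terms, the stationary point is given by $m(m+a)=Xa/b$, and the phase there equals $\varphi(ab)-ab/2$. By stationary phase \cite[Thm.~7.7.5]{Hor90}, the integral is
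\[
MF^{-1/2}\big((-1)^{ab}w(a/H_1,b/H_2)e(\varphi(ab))+O(1/F)\big)
\]
with $w$ tame. These terms exist only if $H_1,H_2\gg1$, and they contribute $O(D+1)$, since $G=F/N$.

If $G_M=T^{97/312}$, then $N\le X^{5/13}$ and Corollary~\ref{co:S} applies. Otherwise we use $H\asymp F/M_*$ in Proposition~\ref{pr:pairs}, and get $D\ll(T/G)^{2/15}M_*^{17/30}\ll G_M$. This proves \eqref{eq:annular}.

For \eqref{eq:local}, take a Schwartz majorant $k$ of the indicator function of $[-1,1]$, with $\tilde k$ supported in $[-1,1]$. Choose $n$ with $8T\le2^nG_M<16T$, and multiply $\tilde k(\omega)$ by
\[
\tilde K(\omega)=\tilde K(2^n\omega)+\sum_{0\le i<n}\big(\tilde K(2^i\omega)-\tilde K(2^{i+1}\omega)\big).
\]
In $\int k(\frac{t-T'}{G_M})|P_M|^2dt$, the first piece detects only the diagonal and gives $O(G_M)$. The $i$-th piece is $2^{-i}k_i(v/2^i)$ with $k_i$ annular. We apply \eqref{eq:annular} with $G=2^iG_M$ and sum over $i$.
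\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\Psi(v)=\int_v^\infty K$ and $R(v)=\mathbf 1_{v<0}-\Psi(v)$. The function $R$ decays rapidly, and all its moments vanish because $\tilde K=1$ near $0$. The function $k(v)=R(v/2)-R(v)=\Psi(v)-\Psi(v/2)$ is annular. Let $G_0\asymp T^{2/3}$ be a power of $2$. Then
\[
\cE_\tau(T)=\int_0^\infty(\Psi+R)\Big(\frac{t-T}{G_0}\Big)\big(|\zeta(\tau+it)|^2-m_\tau(t)\big)dt.
\]
In the term with $\Psi$, bounded $t$ and $t>2T$ contribute $O(1)$. A smooth dyadic partition of the rest and Lemma~\ref{le:smooth} give $O(T^\eps(1+T^{-2\kappa}))$.

In the term with $R$ only $|t-T|\le T/2$ matters, and $m_\tau$ contributes $O(1)$ by Taylor's formula. By \eqref{eq:blocks} we are left with
\[
\sum_{M,M'\le T}(MM')^{-\kappa}\int_\R R\Big(\frac{t-T}{G_0}\Big)P_M(t)\overline{P_{M'}(t)}\,dt.
\]
For any power of two $G'\le G_0$ we have $R(v/G_0)=R(v/G')+\sum_{G'\le G<G_0}k(v/G)$, where $G$ runs over powers of $2$. If $\frac14\le M/M'\le4$, we take $G'\asymp G_M$ and bound the terms with $k$ by \eqref{eq:annular}. Otherwise we take $G'=4$, and the terms with $k$ vanish because $|\log(n/m)|\ge\log2$. In both cases the term with $R(v/G')$ is $O(T^\eps(G_MG_{M'})^{1/2})$, by \eqref{eq:local} and the Cauchy--Schwarz inequality. Therefore
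\[
\cE_\tau(T)\ll T^\eps\max_{M\le T}M^{-2\kappa}G_M.
\]
Finally, $M^{-2\kappa}\le T^{\max\{0,-2\kappa\}}M_*^{-\delta/2}$ and $G_M\le T^{\vartheta(\tau)}M_*^{\delta/2}$.
\end{proof}

\subsection{The short sums}\label{sec:short}

We use Vinogradov's mean value theorem in degree six \cite[Thm.~1.1]{BDG16}: the sum $E_Y(\alpha)=\sum_{n\le Y}e(\alpha_1n+\dots+\alpha_6n^6)$ satisfies $\int_{[0,1]^6}|E_Y|^{42}d\alpha\ll Y^{21+\eps}$.

\begin{proof}[Proof of Proposition~\ref{pr:short}]
The hypothesis means that $N^{7/3}\le F\le N^3$. If $H\ge F^{2/7}$, Proposition~\ref{pr:pairs} gives $S\ll NF^{-1/98}\le N^{41/42}$. So assume that $H=H_2\le F^{2/7}$.

As $N\le X^{1/3}$, we may replace $\varphi(ab)$ by $2\sqrt{Xab}$, absorbing the difference into $w$. Put $Y=\lfloor HF^{-1/7}\rfloor$, replace $b$ by $b+n$, and average over $1\le n\le Y$. Let $c_i(a,b)$ be the $i$-th Taylor coefficient of $n\mapsto2\sqrt{Xa(b+n)}+a(b+n)/2$. The remainder after degree six has derivative $O(FY^6/H^7)=O(1/Y)$. By partial summation, the sum over $n$ is
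\[
\ll E^*(\alpha):=|E_Y(\alpha)|+Y^{-1}\sum_{Y'\le Y}|E_{Y'}(\alpha)|
\]
for every $\alpha$ in the box $|\alpha_i-c_i(a,b)|\le Y^{-i}$, $1\le i\le6$.

Regard these $O(N)$ boxes as subsets of $(\R/\Z)^4\times\R^2$. Each has volume $\asymp Y^{-21}$. Let $\nu(\alpha)$ count the boxes containing $\alpha$, and let $\mathcal N$ count the ordered pairs of boxes that meet. On the support of $\nu$ we have $\alpha_6\ll1$ and $\alpha_5\ll B:=1+FN^{-5/2}$. H\"older's inequality gives
\begin{align*}
S\ll Y^{20}\int\nu E^*d\alpha&\ll Y^{20}(NY^{-21})^{\frac{40}{42}}(\mathcal NY^{-21})^{\frac1{42}}(BY^{21+\eps})^{\frac1{42}}\\
&\ll X^\eps(N^{40}\mathcal NB)^{\frac1{42}}.
\end{align*}

It remains to show that $\mathcal N\ll N^{1+\eps}$. Suppose that the boxes of $(a,b)$ and $(a+l,b+k)$ meet. For $i=5,6$, the coefficient $c_i$ is a constant multiple of $\sqrt{Xa}\,b^{1/2-i}\asymp FH^{-i}$. So the two values of $c_5$ have ratio $1+O(F^{-2/7})$, and those of $c_6$ have ratio $1+O(F^{-1/7})$. Hence $k/b\ll F^{-1/7}$ and $1+l/a=(1+k/b)^9+O(F^{-2/7})$, which gives
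\[
ak\ll NF^{-1/7},\qquad bl-9ak\ll NF^{-2/7}.
\]
If $kl=0$, then $k,l\ll HF^{-2/7}\le1$, and there are $O(N)$ such pairs. Otherwise there are $O(N^2F^{-3/7})=O(N)$ choices of the nonzero integers $ak$ and $bl$, and the divisor bound finishes the proof.
\end{proof}

\subsection{The twentieth moment of theta functions}\label{sec:theta}

For $L\ge1$ and an amplitude $a=a(r)$, define
\[
\psi_L[a](s)=L^{-1/2}a(s/L)\,e\Big(\frac{s^3}{3L}\Big).
\]
If $a$ is supported in a fixed interval, then $\cA(\psi_L[a],\psi_L[a])$ is supported in $\xi_1\ll L$. Three integrations by parts, with \eqref{eq:crude} and \eqref{eq:factor}, give
\begin{equation}\label{eq:crudetheta}
\|\psi_L[a]\|_*\ll L^2\|a\|_{C^3}.
\end{equation}
For $A\ge1$, let $a_j(r)=a(r)\beta(Ar-j)$ and $a_j'(r)=a(\frac{r+j}A)\beta(r)$. Expanding $s^3$ about $jL/A$, we find
\begin{equation}\label{eq:scaletheta}
\psi_L[a_j]=A^{-1/2}V_j\,\psi_{LA^{-3/2}}[a_j'].
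\end{equation}
Here $V_j$ is the dilation by $A^{-1/2}$, followed by the chirp with $b=j/A$, a modulation, a translation and a scalar. Its matrix is $g_j$. If $a$ is tame, then so is $a_j'$, uniformly in $A$ and $j$.

\begin{proposition}\label{pr:theta}
For every $\eps>0$ there is a Schwartz seminorm $\mathfrak s$ such that $\|\psi_L[a]\|_*\le L^\eps\mathfrak s(a)$ for all $L\ge1$ and all Schwartz functions $a$.
\end{proposition}

\begin{proof}
Let $a$ be tame, fix a small $\eta>0$, and suppose that $A\ge2$ and $A^6\le L\le A^{1/\eta}$. We check the hypotheses of Lemma~\ref{le:step} for $\phi_j=\psi_L[a_j]$.

Put $\hbar=L^{-2}\le A^{-12}$, and let $\mathcal F_v$ be the free evolution with $b=\hbar v$. For $|u|\le A^5$, let $U_u$ be the dilation by $\lambda=(1+3\hbar u_3)^{1/3}$, followed by $\mathcal F_{u_4}$, followed by multiplication by $e(u_1s/L+\hbar u_2s^2)$. All these operators have matrix $I+O(A^{-7})$. Let $n$ be large in terms of $\eta$.

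The dilation replaces the amplitude $a_j$ by $e(u_3r^3)\lambda^{1/2}a_j(\lambda r)$. Let $c_0(u_3,r)$ be the Taylor polynomial of degree $n$ in $u_3$ of $\lambda^{1/2}a_j(\lambda r)$. The $k$-th derivative in $r$ of the remainder is $O(A^{k-6n})$. By \eqref{eq:crudetheta}, replacing the amplitude by $e(u_3r^3)c_0$ costs $O(L^2A^{15-6n})$ in $\|\cdot\|_*$.

Next, write $\partial=\frac1{2\pi i}\frac d{dr}$. On amplitudes, the group $\mathcal F_v$ has generator $2\pi i(r^2+\hbar\partial)^2$. For an amplitude $e(u_3r^3+vr^4)c$, the evolution equation becomes $\frac{dc}{dv}=\mathcal Lc$, where
\[
\mathcal L=2\pi i\Big(\big(r^2+\hbar(\partial+3u_3r^2+4vr^3)\big)^2-r^4\Big).
\]
Define $c_{m+1}=\int_0^v\mathcal Lc_m\,dv$ and $c=c_0+\dots+c_n$. Each $c_m$ is a polynomial in $u_3,v$ whose coefficients are supported in the support of $a_j$. Since $\hbar A^{10}\le A^{-2}$, induction gives $\partial^kc_m\ll A^{k-2m}$ for $|u_3|,|v|\le A^5$. We have $\frac{dc}{dv}-\mathcal Lc=-\mathcal Lc_n$, so Duhamel's formula gives
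\begin{align*}
\mathcal F_{u_4}\psi_L[e(u_3r^3)c_0]={}&\psi_L[e(u_3r^3+u_4r^4)c|_{v=u_4}]\\
&+\int_0^{u_4}\mathcal F_{u_4-v}\,\psi_L[e(u_3r^3+vr^4)\mathcal Lc_n]\,dv.
\end{align*}
By \eqref{eq:crudetheta}, the integral has seminorm $O(L^2A^{20-2n})$. Thus (i) holds with
\[
P_j(u)=\psi_L[e(u_1r+u_2r^2+u_3r^3+u_4r^4)\,c|_{v=u_4}].
\]
Condition (ii) follows from \eqref{eq:crudetheta}. Condition (iii) holds because $\Theta_x$ is a distribution and multiplication by a polynomial in $u$ does not enlarge Fourier support.

Now start from a large $L_0$ and take $A=L_0^\eta$. We apply Lemma~\ref{le:step} with $\eps=\eta$ and \eqref{eq:scaletheta} until $1\le L<A^6$, which takes at most $1/\eta$ steps. Then we use \eqref{eq:crudetheta}. This gives $\|\psi_{L_0}[a]\|_*\ll A^{13}=L_0^{13\eta}$.

For a Schwartz function $a$, use \eqref{eq:scaletheta} with $A=1$ and all $j\in\Z$. As $\|g_j\|\ll1+|j|$, Remark~\ref{re:Ck} gives $\|\psi_L[a]\|_*\ll L^\eps\sum_j(1+|j|)\|a_j'\|_{C^k}$ for some $k=k(\eps)$.
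\end{proof}

\subsection{The twelfth moment of lattice sums}\label{sec:cone}

Let $W>0$ and $L^2\ge\max\{1,W\}$. For $w$ tame on the half-plane $\rho_1>0$, define
\[
f_L[w](L\rho)=L^{-1}w(\rho)e(\Phi(\rho)),\qquad\Phi(\rho)=-\frac{Z\rho_2^2}{4\rho_1}+\frac{W\rho_1^3}{12},\qquad Z=\frac{L^4}W.
\]

\begin{proposition}\label{pr:cone}
We have $\|f_L[w]\|_*\ll L^\eps(1+W)^{1/12}$, uniformly in $W$.
\end{proposition}

\begin{proof}
\emph{The case $L^2=\max\{1,W\}$.} If $L=1$ we use \eqref{eq:crude}. So let $L^2=W=Z$. Then $f=f_L[w]$ has phase $-\frac{L\xi_2^2}{4\xi_1}+\frac{\xi_1^3}{12L}$. Write $s+\frac{\xi_1}2=Lr_1$ and $s-\frac{\xi_1}2=Lr_2$, so that $\rho_1=r_1-r_2$. Completing the square, we get
\begin{align*}
\int_\R f(\xi)e(s\xi_2)d\xi_2&=L^{-1}e\big(\tfrac13L^2(r_1^3-r_2^3)\big)\,\mathcal K(r_1,r_2),\\
\mathcal K(r_1,r_2)&=\int_\R w\Big(\rho_1,r_1^2-r_2^2+\frac vL\Big)e\Big(-\frac{v^2}{4\rho_1}\Big)dv\\
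&=e(-\tfrac18)\sqrt{2\rho_1}\int_\R\hat w(\rho_1,\omega)\,e\Big(\omega\rho_1(r_1+r_2)+\frac{\rho_1\omega^2}{L^2}\Big)d\omega,
\end{align*}
where $\hat w$ is the Fourier transform in the second variable. Since $\rho_1\asymp1$ on the support, $\mathcal K$ stays in a bounded set of Schwartz functions.

Expand $\mathcal K=\sum c_{mn}\mathfrak h_m(r_1)\mathfrak h_n(r_2)$ in Hermite functions. The $c_{mn}$ decay rapidly, while each Schwartz seminorm of $\mathfrak h_m$ grows polynomially in $m$. By Fourier inversion, $f=\sum c_{mn}\cA(\psi_L[\mathfrak h_m],\psi_L[\mathfrak h_n])$. Hence \eqref{eq:factor}, the Cauchy--Schwarz inequality and Proposition~\ref{pr:theta} give
\[
\int_\cX|x(f)|^{10}y^{-4}dx\ll L^\eps.
\]
Counting lattice points gives $|x(f)|^2\ll L^2y=Wy$. Therefore $\|f\|_*^{12}\ll L^\eps W$.

\emph{The general case.} Put $r=\frac{\rho_2}{2\rho_1}$, so that the first term of $\Phi$ is $-Z\rho_1r^2$. For $A\ge1$ let
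\[
w_j(\rho)=w(\rho)\beta(Ar-j),\qquad w_j'(\rho)=w\Big(\rho_1,\frac{\rho_2+2j\rho_1}A\Big)\beta(r).
\]
The $w_j'$ are tame, uniformly in $A$ and $j$. Since $\rho_1r^2-\rho_1(r-j/A)^2$ is linear in $\rho$,
\begin{equation}\label{eq:scalecone}
f_L[w_j]=A^{-1/2}V_j\,f_{L/\sqrt A}[w_j'],
\end{equation}
where $V_j\in\mathcal G$ has matrix $g_j$, and $W$ is the same on both sides.

Fix a small $\eta>0$, and suppose that $A$ is large and $A^6\max\{1,W\}\le L^2\le A^{2/\eta}$. Then $Z\ge A^{12}\max\{1,W\}$. For $|u|\le A^5$ define
\[
(U_uf)(\xi)=e\Big(\frac{u_1\xi_1+u_2\xi_2/2}L\Big)f(g\xi),\qquad g=\begin{pmatrix}1+\frac{u_3}{3Z}&\frac{u_4}{2Z}\\0&(1+\frac{u_3}{3Z})^{-1}\end{pmatrix}.
\]
The substitution $\rho\mapsto g\rho$ multiplies $-Z\rho_1r^2$ by $(1+\frac{u_3}{3Z})^{-2}(1+\frac{u_3}{3Z}+\frac{u_4r}Z)^{-1}$. Hence
\[
(U_uf_L[w_j])(L\rho)=L^{-1}e\big(\Phi(\rho)+\rho_1(u_1+u_2r+u_3r^2+u_4r^3)\big)\cdot w_j(g\rho)e(\Delta(u,\rho)),
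\]
where $\Delta$ is real. Its first derivatives in $u$ are $O((|u|+W)/Z)$, and those of order $k\ge2$ are $O(Z^{1-k})$. So the derivatives of order $k$ in $u$ of $w_j(g\rho)e(\Delta)$ are $O(A^{-6k})$.

Define $P_j(u)$ by replacing $w_j(g\rho)e(\Delta)$ with its Taylor polynomial of degree $n$ at $u=0$. By \eqref{eq:crude}, the error has seminorm $O(L^2A^{-n})$. This gives condition (i) of Lemma~\ref{le:step} for large $n$, and (ii) also follows from \eqref{eq:crude}. The Taylor coefficients are supported in the support of $w_j$, which gives (iii).

Start from a large $L_0$ and take $A=L_0^\eta$. We apply Lemma~\ref{le:step} with $\eps=\eta$, at most $2/\eta$ times, until $A'=L^2/\max\{1,W\}$ lies in $[1,A^6)$. Then we use \eqref{eq:scalecone} with $A'$ in place of $A$, together with the triangle inequality. This brings us to the first case, at a total cost $O(A^c)$ with $c$ absolute. As $\eta$ is arbitrary, the result follows.
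\end{proof}

\subsection{The long sums}\label{sec:long}

\begin{proof}[Proof of Proposition~\ref{pr:long}]
Assume that $H_2\ge H_1$, and put
\[
J=F^{1/3},\qquad L^2=N/J,\qquad W=N^2/F.
\]
Then $Z=J$, and the hypotheses give $L^2\ge\max\{1,W\}$, $W\le J$ and $V\le J$.

\emph{Sectors.} Write $S=\sum_jS_j$ by inserting $\beta(\frac J2\log\frac ba-j)$. Only $O(J)$ integers $j$ contribute, and for them $\lambda_j=e^{j/J}\asymp\sqrt V$. Define $m_j\in\mathrm{SL}_2(\R)$ and $\Lambda_j=m_j\Z^2$ by
\[
m_j(a,b)=\Big(\frac{\lambda_ja+b/\lambda_j}{2\sqrt J},\ \sqrt J\,(b/\lambda_j-\lambda_ja)\Big).
\]
If $m_j(a,b)=L\rho$, then $\lambda_ja=\sqrt N(\rho_1-\frac{\rho_2}{2J})$ and $b/\lambda_j=\sqrt N(\rho_1+\frac{\rho_2}{2J})$. So the weight in $S_j$ is tame as a function of $\rho$, and
\[
\varphi(ab)=2F\rho_1+\Phi(\rho)+O(FJ^{-4}+WJ^{-2}+N^{5/2}X^{-3/2}).
\]
The error is bounded together with each of its derivatives in $\rho$, so we absorb it into the weight. We absorb $(-1)^{ab}e(2F\rho_1)$ into $\chi$. Thus $S_j=L\,x_j(f_L[w^{(j)}])$, where $w^{(j)}$ is tame and $x_j\in\cX$ has lattice $\Lambda_j$.

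\emph{Passing to an average.} Let $\mathcal U$ be the set of $g\in\mathrm{SL}_2(\R)$ with $|g_{11}-1|\le1/J$, $|g_{12}|\le1/J$ and $|g_{21}|\le1$. Its Haar measure is $\asymp J^{-2}$. For $g\in\mathcal U$, the map $g^{-1}$ is within $O(1/J)$ of the shear $\rho\mapsto(\rho_1,\rho_2-g_{21}\rho_1)$. The shear changes $\Phi$ by a linear form, and all derivatives of $\Phi$ are $O(J)$. Hence $f_L[w^{(j)}](g^{-1}\xi)=e(z\cdot\xi)f_L[w'](\xi)$ for some $z$, with $w'$ in a tame family $\mathcal W$. It follows that
\begin{equation}\label{eq:thick}
|S_j|\le L\,\mathcal M(g\Lambda_j)\quad(g\in\mathcal U),\qquad\mathcal M(\Lambda)=\sup_{w'\in\mathcal W}\ \sup_{x=(\Lambda,\chi)}|x(f_L[w'])|.
\end{equation}

For fixed $w'$ and $\Lambda$, the function $x(f_L[w'])^6$ is a trigonometric polynomial in $\chi$ with $O(L^2y)$ frequencies. So its squared supremum is $O(L^2y)$ times its mean square. To handle the supremum over $w'$, write $w'$ as a fixed cutoff times a Fourier series with uniformly rapidly decaying coefficients, and use Remark~\ref{re:Ck}. Proposition~\ref{pr:cone} then gives
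\begin{equation}\label{eq:max}
\int\mathcal M(\Lambda)^{12}y^{-6}d\Lambda\ll L^{2+\eps}(1+W).
\end{equation}

\emph{Spacing.} We claim that the map $(j,g)\mapsto g\Lambda_j$, with $g\in\mathcal U$, is $O(1)$-to-one. Fix $(j,g)$ and suppose that $g\Lambda_j=g'\Lambda_{j'}$. Then $Q=m_{j'}^{-1}g'^{-1}g\,m_j\in\mathrm{SL}_2(\Z)$. The entries of $g'^{-1}g-I$ are $O(1/J)$, except for the lower left one, which is $O(1)$. Therefore, for some $c=O(1)$,
\begin{equation}\label{eq:Q}
\begin{pmatrix}Q_{11}\lambda_{j'}/\lambda_j&Q_{12}\lambda_j\lambda_{j'}\\Q_{21}/(\lambda_j\lambda_{j'})&Q_{22}\lambda_j/\lambda_{j'}\end{pmatrix}=\begin{pmatrix}1-c&c\\-c&1+c\end{pmatrix}+O(1/J).
\end{equation}
If $Q_{12}\ne0$, then $V\ll1$. If $Q_{12}=0$, then $c\ll1/J$ and $Q_{21}\ll V/J\le1$. In both cases $Q$ is bounded. Adding the entries in the first row of \eqref{eq:Q} gives $\lambda_{j'}(Q_{11}/\lambda_j+Q_{12}\lambda_j)=1+O(1/J)$. So each $Q$ allows $O(1)$ values of $j'$, and these determine $g'$. This proves the claim.

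Since $y(g\Lambda_j)\asymp y(\Lambda_j)$ for $g\in\mathcal U$, integrating \eqref{eq:thick} over $\mathcal U$ and using \eqref{eq:max} yields
\begin{equation}\label{eq:twelve}
\sum_j|S_j|^{12}y(\Lambda_j)^{-6}\ll J^2L^{14+\eps}(1+W).
\end{equation}

\emph{Heights.} Let $(a,b)\in\Z^2$ be nonzero. If $ab\le0$, then $|m_j(a,b)|^2\gg J/V\ge1$. If $ab=n>0$, then with $v=\frac12\log\frac ba-\frac jJ$ we have
\[
|m_j(a,b)|^2=\frac nJ\cosh^2v+4Jn\sinh^2v\ge\frac nJ(1+J^2v^2).
\]
Only $n\le J$ can affect the height, so $\sum_jy(\Lambda_j)\ll J+J\sum_{n\le J}d(n)/n\ll J^{1+\eps}$, where $d$ is the divisor function. By H\"older's inequality and \eqref{eq:twelve},
\[
S\ll\Big(\sum_jy(\Lambda_j)^{\frac6{11}}\Big)^{\frac{11}{12}}\big(J^2L^{14+\eps}(1+W)\big)^{\frac1{12}}\ll X^\eps J^{1/2}N^{7/12}(1+W)^{1/12}.\qedhere
\]
\end{proof}

\section{Numerical bounds}\label{sec:num}

We start from an identity of Motohashi \cite[Thm.~4.1]{Mot97}. Let $g$ be entire, real on $\R$, and rapidly decreasing in every horizontal strip. Put $g_c(\xi)=\int_\R g(t)\cos(\xi t)dt$ and $\mu(t)=\Re\frac{\Gamma'}\Gamma(\frac12+it)+2\gamma-\log2\pi$. Then
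\begin{gather}
\int_\R|\zeta(\tfrac12+it)|^2g(t)dt=\int_\R\mu(t)g(t)dt+2\pi\Re g(i/2)+4\sum_{n\ge1}d(n)I_n,\label{eq:mot}\\
I_n=\int_0^\infty\frac{g_c(\log(1+1/y))}{\sqrt{y(y+1)}}\cos(2\pi ny)\,dy.\nonumber
\end{gather}
As in the argument of Jutila made explicit in \cite{SS21}, we combine Gaussian smoothing with positivity. Unlike that argument, ours needs no saddle point asymptotics.

\begin{proof}[Proof of Theorem~\ref{th:explicit}]
Put $G=2T^{1/3}>9.28$ and $\mathcal Q=T^{1/3}\log T>21.37$. Let $g=g_0\pm g_1$, where
\[
g_0(t)=\int_{-T}^T\frac{e^{-(t-v)^2/2G^2}}{\sqrt{2\pi}\,G}dv,\qquad g_1(t)=\frac{e^{-(t-T)^2/2G^2}+e^{-(t+T)^2/2G^2}}2.
\]
The Gaussian tail bound gives $|g_0-\mathbf 1_{[-T,T]}|\le g_1$. So the two choices of $g$ majorize and minorize $\mathbf 1_{[-T,T]}$. Moreover $|g-\mathbf 1_{[-T,T]}|$ is at most $2g_1$ and has integral $\sqrt{2\pi}\,G$.

\emph{The main term.} By Stirling's formula, $\int_0^T\mu$ equals the main term of \eqref{eq:E} plus $O^*(1/T)$. Binet's formula gives $|\frac{\Gamma'}\Gamma(s)-\log s|\le1/\Re s$, whence $|\mu(t)|\le\log T+3+\big||t|-T\big|/T$. Also $\pi|g(i/2)|\le3.2$. So \eqref{eq:mot} gives, for one of the two choices of $g$,
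\begin{align}
|\cE(T)|&\le\sqrt{\tfrac\pi2}\,G(\log T+3)+\frac{2G^2+1}T+3.2+2\sum_nd(n)|I_n|\nonumber\\
&\le4.4\,\mathcal Q+2\sum_nd(n)|I_n|.\label{eq:expl}
\end{align}

Put $\xi=\log(1+1/y)$, $s=(y^2+y)^{-1/2}=2\sinh\frac\xi2$ and $x=G\xi$. Then $\frac{d\xi}{dy}=-s^2$, $\frac{d^2\xi}{dy^2}\ge2s^3$ and $\xi\le s\le\xi e^{\xi^2/24}$. We have $I_n=\int_0^\infty h\cos(2\pi ny)dy$, where
\[
h=2B_1\sin T\xi\pm2B_2\cos T\xi,\qquad B_1=\frac s\xi e^{-x^2/2},\qquad B_2=\sqrt{\tfrac\pi2}\,xB_1.
\]

\emph{The terms $n\le T^{2/3}$.} As functions of $\xi$, $B_1$ is decreasing and $B_2$ is log-concave. They satisfy $B_1\le e^{-0.499x^2}$ and $B_2\le1.1e^{-x^2/4}$. So $B=\pm B_2-iB_1$ vanishes at infinity and has variation at most $3.2e^{-x^2/4}$ on $[\xi,\infty)$.

Now $I_n$ is the real part of the sum of the two integrals $\int Be^{i(T\xi\pm2\pi ny)}dy$. For monotonic $\phi'$ we use the derivative tests
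\[
\Big|\int e^{i\phi}\Big|\le\frac2{\min|\phi'|},\qquad\Big|\int e^{i\phi}\Big|\le\frac{4\sqrt2}{\min|\phi''|^{1/2}}.
\]
With the minus sign, $|\phi'|\ge2\pi n$. With the plus sign, $\phi'\ge\pi n$ where $s^2\le\pi n/T$, and $\phi''\ge2T(\pi n/T)^{3/2}$ elsewhere. At the dividing point $s^2<0.68$, so $\xi^2\ge0.94s^2$ and $x^2/4\ge n/Y$, where $Y=T^{1/3}/2.9$. Partial integration gives
\[
|I_n|\le\frac{3.06}n+5.43\,T^{1/4}n^{-3/4}e^{-n/Y}.
\]
Since $\sum_{n\le v}d(n)\le v(\log v+1)\le v(\log Y+v/Y)$ for $v\ge1$,
\[
\sum_nd(n)n^{-3/4}e^{-n/Y}\le\Gamma(\tfrac14)Y^{1/4}(\log Y+\tfrac12)\le0.927\,T^{1/12}\log T.
\]
So these terms contribute at most $6.12(1+\frac23\log T)^2+10.1\mathcal Q\le14.9\mathcal Q$ to \eqref{eq:expl}.

\emph{The terms $n>T^{2/3}$.} Consider the complex disc of radius $2/T$ about $\xi\ge0$. As $2G/T<0.19$, on this disc
\[
|B_1|+|B_2|\le1.26(1+x)e^{-0.499x^2+0.19x+0.021}\le2.6e^{-x^2/4},
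\]
and so $|h|\le20e^{-x^2/4}$. By Cauchy's estimates, $|\partial_\xi^kh|\le10T^ke^{-x^2/4}$ for $k=1,2$. Hence
\[
\int_0^\infty|\partial_y^2h|\,dy=\int_0^\infty|\partial_\xi(s^2\partial_\xi h)|\,d\xi\le10\int_0^\infty(T^2\xi^2+2T\xi)e^{-0.248G^2\xi^2}d\xi\le5T.
\]
Two integrations by parts give $|I_n|\le0.127\,T/n^2$. As $\sum_{n>v}d(n)n^{-2}\le2(\log v+2)/v$, these terms contribute at most $0.6\mathcal Q$ to \eqref{eq:expl}. In total, $|\cE(T)|\le19.9\,\mathcal Q$.
\end{proof}

\textbf{Limits of the argument.} The exponent $\frac{97}{312}$ comes from $N=X^{7/26}$, where Propositions~\ref{pr:short} and \ref{pr:long} meet. Better bounds for the short sums would lower it, but not below $\frac4{13}$ without a further idea. To reach $\frac14$ through Lemma~\ref{le:blocks}, one would need $S\ll X^\eps N^{3/4}$ for all $N\le X^{1/2}$, which we cannot prove.

\end{document}
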